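# Isometries and orthogonally additive polynomials on the $L^p$-spaces of arbitrary von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all linear isometries $L^p(M)\to L^p(N)$, surjective or not, for arbitrary von Neumann algebras and $0<p<\infty$, $p\ne2$. This removes the traces from Yeadon's theorem and answers two questions of Sherman. The result follows from a classification of all bounded linear maps that preserve orthogonality. We also extend the Alaminos–Godoy–Villena representation of orthogonally additive polynomials to arbitrary von Neumann algebras, for locally convex or quasi-Banach range spaces.

## 1. Introduction and results

Throughout, $M$ and $N$ are arbitrary von Neumann algebras, linear maps are complex-linear, and $L^p(M)$, $0<p<\infty$, is Haagerup's space. We identify $\varphi\in M_*^+$ with its density, so the positive elements of $L^p(M)$ are the powers $\varphi^{1/p}$. We write $x\perp y$ if $x^*y=xy^*=0$.

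Alaminos, Godoy and Villena [1] proved that, for semifinite $M$, a continuous $m$-homogeneous polynomial on $L^p(M)$ that is additive on orthogonal positive elements is a linear function of $x^m$. The general question behind this theorem is how much structure is determined by orthogonality. Its central case is the classification of isometries, which preserve orthogonality when $p\neq2$.

The tracial proofs approximate by linear combinations of orthogonal projections. This is unavailable in type III, where some states admit no nontrivial orthogonal decomposition at all.

### Previous results

Extending work of Banach and Lamperti, Yeadon [18] classified the isometries $T:L^p(M)\to L^p(N)$, $1\le p\ne2$, for semifinite $M$ and $N$. For general algebras, Watanabe [17] showed that an isometry yields a Jordan embedding. Formula (1) below was known for $1\le p\ne2$ in the following cases:

* $M$ is semifinite, or $T$ is a 2-isometry (Junge–Ruan–Sherman [6]);
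* $T$ is surjective (Sherman [12]);
* $p=1$ (Kirchberg and Sherman; see [13, §3]);
* $M$ has certain variants of Watanabe's *extension property* (Sherman [13]).

The extension property asks that continuous, nonnegative, positively homogeneous, orthogonally additive functions on $L^p(M)_+$ be additive. Sherman verified it for "approximately semifinite" algebras without a type $\mathrm I_2$ summand. He asked whether every isometry has the form (1), and whether (1) always defines an isometry [13, Questions 1.1 and 1.3]. Recent work [2, 4] still uses these restricted versions.

Orthogonality-preserving maps were classified in the semifinite case by Le Merdy–Zadeh [9] and Hong–Ray–Wang [5].

### New results

**Theorem A.** *Let $0<p<\infty$, $p\ne2$. Consider triples $(J,Q,w)$ in which*

* *$J:M\to N$ is a normal Jordan $*$-monomorphism,*
* *$Q:N\to M$ is a normal unital positive map with $Q\circ J=\mathrm{id}_M$,*
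* *$w\in N$ is a partial isometry with $w^*w=J(1)$.*

*For every such triple, the formula*
$$T(\varphi^{1/p})=w\,(\varphi\circ Q)^{1/p}\qquad(\varphi\in M_*^+)\tag{1}$$
*extends to a linear isometry $L^p(M)\to L^p(N)$. Conversely, every linear isometry arises from exactly one triple in which $Q$ is faithful on $J(1)NJ(1)$.*

This answers both questions of Sherman, whose positive projection is $J\circ Q$.

To state the more general result, let $\pi:M\to N$ be a normal $*$-homomorphism or $*$-antihomomorphism, not necessarily unital, with kernel $M(1-z)$. A *weighted expectation along $\pi$* is a map $E:N\to M$ of the form
$$E(y)=c\,\pi^{-1}\big(E_0(\pi(1)y\pi(1))\big).$$
Here $E_0:\pi(1)N\pi(1)\to\pi(M)$ is a faithful normal conditional expectation, $\pi^{-1}$ takes values in $Mz$, and $c=E(1)$ is a positive central element with support $z$.

By the standard facts (P2) below, $\varphi^{1/p}\mapsto(\varphi\circ E)^{1/p}$ extends to a linear map $\iota_E:L^p(M)\to L^p(N)$ with
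$$\|\iota_Ex\|_p=\|c^{1/p}x\|_p,\qquad \iota_E(axb)=\pi(a)\,\iota_E(x)\,\pi(b).\tag{2}$$
For an antihomomorphism, $a$ and $b$ are interchanged on the right.

**Theorem B.** *Let $0<p<\infty$. For a bounded linear map $T:L^p(M)\to L^p(N)$ the following are equivalent.*

1. *$Tx\perp Ty$ whenever $x,y\ge0$ and $x\perp y$.*
2. *$Tx\perp Ty$ whenever $x\perp y$.*
3. *$T=w(\iota_{E_1}+\iota_{E_2})$, where $E_1$ and $E_2$ are weighted expectations along a homomorphism $\pi_1$ and an antihomomorphism $\pi_2$ with $\pi_1(1)\perp\pi_2(1)$, and $w\in N$ satisfies $w^*w=\pi_1(1)+\pi_2(1)$.*

*In that case $\|Tx\|_p=\|(E_1(1)+E_2(1))^{1/p}x\|_p$ for all $x$.*

**Corollary C.**

*(a) For $p\ne2$, $L^p(M)$ embeds linearly and isometrically in $L^p(N)$ if and only if, for some central projection $z$, the algebra $Mz\oplus(M(1-z))^{\rm op}$ is isomorphic to the range of a faithful normal conditional expectation on a corner of $N$. In particular, embeddability does not depend on $p\neq 2$.*

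*(b) For $1\le p<\infty$, the range of every linear isometry $L^p(M)\to L^p(N)$ is contractively complemented.*

*(c) If $M$ is of type III and $p\ne q$ lie in $(0,\infty)$, every bounded orthogonality-preserving linear map $L^p(M)\to L^q(N)$ is zero.*

**Theorem D.** *Let $0<p<\infty$ and $m\ge2$, and let $X$ be a Hausdorff locally convex space or a quasi-Banach space. Let $P:L^p(M)\to X$ be a continuous $m$-homogeneous polynomial with $P(x+y)=P(x)+P(y)$ for all orthogonal $x,y\ge0$. Then there is a unique continuous linear map $\Phi:L^{p/m}(M)\to X$ such that*
$$P(x)=\Phi(x^m)\qquad(x\in L^p(M)).$$

The main new step for Theorems A and B is that orthogonality alone forces a map to be the sum of a bimodule map and a reversed bimodule map (§3). This bypasses the extension property, which we do not settle. Theorem D follows from a difference equation and Liouville's theorem (§6). In the semifinite case [1] allows arbitrary topological vector spaces $X$; our use of Liouville's theorem is the reason for the restriction on $X$.

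## 2. Known facts used in the proofs

Elements of $L^p(M)$ are measurable operators affiliated with the continuous core of $M$, and products are taken in that $*$-algebra [16]. We write $s_l,s_r,s$ for left supports, right supports and supports. These projections, and the partial isometries in polar decompositions, belong to $M$.

**(P1)** [16; 7, §1; 10, Lemma 3.2] If $x\perp y$, then $\|x+y\|_p^p=\|x\|_p^p+\|y\|_p^p$. Each $x\in eL^p(M)e=L^p(eMe)$ equals $x_1-x_2+i(x_3-x_4)$, with $x_j\ge0$ in the same corner and $\|x_j\|_p\le C_p\|x\|_p$. If projections $e_i$ increase to $e$, then $e_ix\to ex$ and $xe_i\to xe$ for every $x\in L^p(M)$. For $h\in L^p(M)_+$, the space $Mh$ is dense in $L^p(M)s(h)$. The power maps between positive cones are continuous.

**(P2)** [16; 7, §2; 13] A $*$-isomorphism or $*$-anti-isomorphism $\pi$ induces a linear isometry $\varphi^{1/p}\mapsto(\varphi\circ\pi^{-1})^{1/p}$, which respects or reverses the module actions. A faithful normal conditional expectation $E_0:N\to M$ onto a subalgebra induces an inclusion of cores, and hence a linear isometric $M$-bimodule map $\varphi^{1/p}\mapsto(\varphi\circ E_0)^{1/p}$. For $p\ge1$ this map has a contractive left inverse.

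**(P3)** For a positive measurable $h$ and compact $K\subset(0,\infty)$, put $h_K^\zeta=h^\zeta1_K(h)$, a bounded operator depending holomorphically on $\zeta\in\mathbb C$. If $Y=s(h)Ys(k)$ is measurable and $1_K(h)Y1_K(k)=0$ for all $K$, then $Y=0$. Indeed, $1_K(h)Y1_{K'}(k)=0$ for all $K,K'$, and these projections increase to the supports.

**(P4)** (Raynaud–Xu [11, Appendix]) For $0<p<\infty$, $p\ne2$, we have $x\perp y$ if and only if
$$\|x+y\|_p^p+\|x-y\|_p^p=2\|x\|_p^p+2\|y\|_p^p .$$

**(P5)** (Bunce–Wright [3]) If $M$ has no type $\mathrm I_2$ summand, every bounded, finitely additive, Banach-space-valued measure on its projections extends to a bounded linear map on $M$.

**(P6)** (Størmer [14]) A normal Jordan $*$-homomorphism is the sum of a normal $*$-homomorphism and a normal $*$-antihomomorphism with orthogonal units.

**(P7)** [15, §§VIII.2–3, IX.4] Let $\varphi,\psi$ be faithful normal semifinite weights.

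* (Takesaki) If a unital von Neumann subalgebra is $\sigma^\psi$-invariant and $\psi$ is semifinite on it, then it is the range of a $\psi$-preserving faithful normal conditional expectation. The modular group of the restricted weight is the restriction of $\sigma^\psi$.
* (Pedersen–Takesaki) If $\psi$ is $\sigma^\varphi$-invariant, then $\psi=\varphi(c\,\cdot)$ for a nonsingular positive $c$ affiliated with the centralizer of $\varphi$, and $\sigma_t^\psi=\operatorname{Ad}c^{it}\circ\sigma^\varphi_t$.
* If $\sigma^\varphi$ is implemented by a continuous one-parameter unitary group in the algebra, the algebra is semifinite.

**(P8)** (Carlson) An entire Banach-space-valued function with $\|G(\zeta)\|\le Ce^{C|\operatorname{Re}\zeta|}$ that vanishes at all nonnegative integers is zero.

**(P9)** A function with values in a quasi-Banach space is *analytic* if it is locally the sum of a power series. Such functions satisfy the identity theorem, and bounded entire functions are constant [8].

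## 3. Orthogonality forces a bimodule structure

**Proposition 1.** *Let $0<p,q<\infty$. Let $T:L^p(M)\to L^q(N)$ be a bounded linear map sending orthogonal positive elements to orthogonal elements. Then $T=T_1+T_2$, where $T_1,T_2$ are bounded and*
$$T_1(axb)=\lambda_1(a)T_1(x)\rho_1(b),\qquad T_2(axb)=\lambda_2(b)T_2(x)\rho_2(a).$$
*Here $\lambda_1,\rho_1$ are normal $*$-homomorphisms and $\lambda_2,\rho_2$ are normal $*$-antihomomorphisms from $M$ to $N$. Moreover,*
$$\lambda_1(1)\perp\lambda_2(1),\qquad\rho_1(1)\perp\rho_2(1),\qquad\rho_j(1)=\bigvee_xs_r(T_jx).$$

*Proof.* As in the work of Lamperti, Yeadon and Watanabe, we start from supports. For a projection $e\in M$ put
$$\lambda(e)=\bigvee_{h\in eL^p(M)_+e}s_l(Th),\qquad\rho(e)=\bigvee_{h\in eL^p(M)_+e}s_r(Th).$$
Then $Tx=\lambda(e)(Tx)\rho(e)$ for $x\in eL^p(M)e$. If $e\perp f$, the hypothesis gives $\lambda(e)\perp\lambda(f)$ and $\rho(e)\perp\rho(f)$.

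**Step 1: off-diagonal elements go to off-diagonal elements.** We claim that if $e\perp f$ and $x\in eL^p(M)f+fL^p(M)e$, then
$$Tx=\lambda(e)(Tx)\rho(f)+\lambda(f)(Tx)\rho(e).\tag{3}$$

By linearity we may assume $x=y+y^*$ with $y\in fL^p(M)e$. Let $y=vh$ be the polar decomposition and put $k=vhv^*\in fL^p(M)_+f$. For real $t$, the elements
$$h+tx+t^2k=(e+tv)h(e+tv)^*,\qquad t^2h-tx+k=(te-v)h(te-v)^*$$
are positive. They are orthogonal, because
$$h(e+tv)^*(te-v)h=t\,h(e-v^*v)h=0 .$$

Put $A=Th$, $B=Tx$ and $C=Tk$. Then $A+tB+t^2C\perp t^2A-tB+C$ for all real $t$. Comparing coefficients of $t$ and $t^2$ in the two orthogonality relations gives
$$A^*B=B^*C,\qquad B^*B=A^*A+C^*C,\qquad BB^*=AA^*+CC^*.$$
The last two identities show that $s_l(B)=s_l(A)+s_l(C)$ and $s_r(B)=s_r(A)+s_r(C)$. Hence
$$B=(\lambda(e)+\lambda(f))B(\rho(e)+\rho(f)),\qquad\lambda(e)B=s_l(A)B,\qquad\lambda(f)B=s_l(C)B.$$
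The first identity gives $A^*B\rho(e)=B^*C\rho(e)=0$, so $\lambda(e)B\rho(e)=0$. Its adjoint gives $C^*B\rho(f)=B^*A\rho(f)=0$, so $\lambda(f)B\rho(f)=0$. This proves (3).

Decomposing elements of $(e+f)L^p(M)(e+f)$ into blocks, we deduce that $\lambda(e+f)=\lambda(e)+\lambda(f)$, and likewise for $\rho$. If $e_i\uparrow e$, then $T(e_ixe_i)\to T(exe)$. Thus $\lambda$ and $\rho$ are completely additive.

Now take $f=1-e$. Since $ex+xe=2exe+exf+fxe$, equation (3) gives
$$T(ex+xe)=\lambda(e)Tx+(Tx)\rho(e)\qquad(x\in L^p(M)).\tag{4}$$

**Step 2: $\lambda$ and $\rho$ extend to normal Jordan homomorphisms.** We treat $\rho$; the argument for $\lambda$ is symmetric.

Uniform approximation by step functions extends $\rho$ consistently to a $*$-homomorphism on each abelian von Neumann subalgebra of $M$. This defines $\rho(a)$ for all self-adjoint $a$, with $\rho(a^2)=\rho(a)^2$. We must show that $\rho$ is additive.

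For a central projection $z$ we have $\rho(az)=\rho(a)\rho(z)$. By complete additivity, it suffices to work on each summand of a central decomposition. On the complement of the type $\mathrm I_2$ summand, additivity follows from (P5).

The type $\mathrm I_2$ summand is a direct sum of algebras $Mz$, each with a faithful normal tracial state $\tau$. The element $h=\tau^{1/p}$ commutes with $M$. Put $k=Th$. For a projection $e\le z$, the orthogonal decomposition $h=eh+(z-e)h$ gives
$$T(eh)=\lambda(e)k=k\rho(e).$$
The elements $eh$ span a dense subspace of $L^p(Mz)$, so the first equality implies $s_r(k)=\rho(z)$. The second expression gives $k\rho(a)=T(ah)$ for self-adjoint $a\in Mz$. Thus $k$ annihilates $\rho(a+b)-\rho(a)-\rho(b)$, which must therefore vanish.

The complex-linear extension of $\rho$ is a Jordan $*$-homomorphism. It is normal because it is completely additive on projections. By linearity and continuity, (4) becomes
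$$T(ax+xa)=\lambda(a)Tx+(Tx)\rho(a)\qquad(a\in M).\tag{5}$$

**Step 3: separating the left and right actions.** By (P6), write $\lambda=\lambda_1+\lambda_2$ and $\rho=\rho_1+\rho_2$, where index 1 denotes the homomorphic part. Let $Mz_0$ be the largest abelian summand of $M$. Assigning this summand to the homomorphic parts, we may assume $\lambda_2(z_0)=\rho_2(z_0)=0$.

Let $D_ax=ax+xa$ and $c=[a,b]$. Then $[D_a,D_b]x=cx-xc$. Applying (5) twice gives
$$\begin{aligned}T(cx-xc)&=[\lambda(a),\lambda(b)]\,Tx-(Tx)\,[\rho(a),\rho(b)]\\&=(\lambda_1(c)-\lambda_2(c))Tx-(Tx)(\rho_1(c)-\rho_2(c)).\end{aligned}$$
Adding and subtracting (5) for $c$, we obtain
$$T(cx)=\lambda_1(c)Tx+(Tx)\rho_2(c),\qquad T(xc)=\lambda_2(c)Tx+(Tx)\rho_1(c).\tag{6}$$
These formulas also hold when $c\le z_0$ is a projection. In that case $c$ is central, so $T(cx)=\lambda(c)Tx=(Tx)\rho(c)$.

Put $T_{ij}x=\lambda_i(1)(Tx)\rho_j(1)$, so that $T=\sum_{i,j} T_{ij}$. Equation (6) implies
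$$\begin{aligned}T_{11}(cx)&=\lambda_1(c)T_{11}x,&T_{11}(xc)&=(T_{11}x)\rho_1(c),\\T_{22}(cx)&=(T_{22}x)\rho_2(c),&T_{22}(xc)&=\lambda_2(c)T_{22}x,\\T_{21}(cx)&=0,&T_{12}(xc)&=0.\end{aligned}\tag{7}$$
The set $\mathcal C$ of those $c\in M$ that satisfy (7) for all $x$ is a norm-closed subalgebra. It contains $Mz_0$ and all commutators.

We show that $\mathcal C=M$. If $v$ is a partial isometry with $v^2=0$, then $v=[vv^*,v]$ and $v^*=[v^*v,v^*]$, so $v^*v\in\mathcal C$. Thus $\mathcal C$ contains every projection $e$ with $e\precsim1-e$.

By a maximality argument, any projection $e\le1-z_0$ is an orthogonal sum $e_1+e_2+e_3$ with $e_1\sim e_2$ and $e_3$ abelian. The projection $e_3$ majorizes no nonzero central projection, so $1-e_3$ has central support 1. Since $e_3$ is abelian, $e_3\precsim1-e_3$. Hence all three summands lie in $\mathcal C$, and $\mathcal C=M$.

Taking $c=1$ in (7) gives $T_{12}=T_{21}=0$. Set $T_j=T_{jj}$. The formula for $\rho_j(1)$ follows from $\rho(1)=\bigvee_xs_r(Tx)$. ∎

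## 4. Bimodule maps

The passage from module maps to conditional expectations appears, for isometries with $p\geq1$, in [6]. We prove the version needed here.

**Proposition 2.** *Let $\lambda,\pi:M\to N$ be normal $*$-homomorphisms. Let $S:L^p(M)\to L^q(N)$ be bounded and linear, with*
$$S(axb)=\lambda(a)S(x)\pi(b),\qquad\bigvee_xs_r(Sx)=\pi(1).$$
*If $q\ne p$, then $\pi(M)$ is semifinite. If $q=p$, then $S=w\,\iota_E$, where $E$ is a weighted expectation along $\pi$, $w^*w=\pi(1)$ and $ww^*\le\lambda(1)$.*

*Proof.* Choose normal states $\varphi_i$ whose supports $e_i$ are orthogonal and sum to 1. Put $h_i=\varphi_i^{1/p}$, and write $k_i=Sh_i=w_i|k_i|$ in polar form. Then $k_i=\lambda(e_i)k_i\pi(e_i)$, so the $k_i$ are mutually orthogonal.

By (P1), each $(Sx)\pi(e_i)=S(xe_i)$ lies in the closure of $\lambda(M)k_i$. So the projection $\pi(e_i)-s_r(k_i)$ annihilates the range of $S$ from the right, and therefore $s_r(k_i)=\pi(e_i)$. Define
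$$w=\sum_iw_i,\qquad\varphi=\sum_i\varphi_i,\qquad\psi=\sum_i|k_i|^q.$$
Then $w^*w=\pi(1)$, $ww^*\le\lambda(1)$ and $\lambda(e_i)w=w\pi(e_i)$. The weights $\varphi$ and $\psi$ are faithful, normal and semifinite on $M$ and $\pi(1)N\pi(1)$, respectively.

**Step 1: intertwining relations.** We claim that
$$\sigma^\psi_{t/q}\circ\pi=\pi\circ\sigma^\varphi_{t/p},\qquad\lambda(a)w=w\pi(a)\quad(a\in M).\tag{8}$$

Fix a finite set of indices, and let $e,h,k$ be the corresponding sums of the $e_i,h_i,k_i$. Thus $k=Sh=w|k|$. By normality it suffices to prove (8) on $eMe$. There $\sigma^\varphi_{t/p}=\operatorname{Ad}h^{it}$, while $\sigma^\psi_{t/q}=\operatorname{Ad}|k|^{it}$ on $\pi(e)N\pi(e)$.

Let $\mathcal A\subset eMe$ be the $\sigma$-weakly dense $*$-algebra of elements with compact Arveson spectrum for $\operatorname{Ad}h^{it}$. Each $a\in\mathcal A$ gives an entire function $\zeta\mapsto a(\zeta)\in\mathcal A$ with
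$$a(it)=h^{it}ah^{-it},\qquad\|a(\zeta)\|\le Ce^{C|\operatorname{Re}\zeta|},\qquad a(\zeta)^*=a^*(-\bar\zeta),\qquad ha=a(1)h.$$
Applying $S$ to the last identity gives
$$k\pi(a)=\lambda(a(1))k.\tag{9}$$
Replace $a$ by $a^*(-1)$ and take adjoints to get $k^*\lambda(a)=\pi(a(1))k^*$. Together with (9), this gives $|k|^2\pi(a)=\pi(a(2))|k|^2$. By induction,
$$|k|^{2n}\pi(a)=\pi(a(2n))|k|^{2n}\qquad(n\ge0).$$

For compact $K\subset(0,\infty)$, consider the entire function
$$G(\zeta)=|k|_K^{\zeta}\,\pi(a)\,1_K(|k|)-1_K(|k|)\,\pi(a(\zeta))\,|k|_K^{\zeta}.$$
The function $G(2\zeta)$ satisfies the hypotheses of Carlson's theorem, so $G=0$. Taking $\zeta=it$ and $\zeta=1$, and using (P3), we obtain
$$|k|^{it}\pi(a)=\pi(a(it))|k|^{it},\qquad|k|\pi(a)=\pi(a(1))|k|.$$
The first identity proves the first part of (8). The second identity and (9) give $\lambda(a(1))w|k|=w\pi(a(1))|k|$. Now $a\mapsto a(1)$ maps $\mathcal A$ onto itself, $s(|k|)=\pi(e)$, and $w\pi(e)=\lambda(e)w$. This proves the second part of (8).

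**Step 2: the expectation.** By (8), $\pi(M)$ is $\sigma^\psi$-invariant. The weight $\psi$ is semifinite on it, since $\psi(\pi(e_i))<\infty$. By (P7), there is a $\psi$-preserving faithful normal conditional expectation $E_0:\pi(1)N\pi(1)\to\pi(M)$.

Write $\ker\pi=M(1-z)$. On $Mz$, the weight $\psi\circ\pi$ has modular group $\sigma^\varphi_{qt/p}$, so it is $\sigma^\varphi$-invariant. By (P7) again,
$$\psi\circ\pi=\varphi(c\,\cdot),\qquad\operatorname{Ad}c^{it}=\sigma^\varphi_{(q/p-1)t}\quad\text{on }Mz,$$
for some positive $c$ affiliated with $Mz$ and having support $z$. If $q\ne p$, it follows that $Mz$ is semifinite.

Suppose $q=p$. Then $c$ is affiliated with the center. For a central projection $z'\le z$, the projection $\pi(z')$ commutes with $|k_i|$ by (8). Hence
$$\varphi_i(cz')=\|k_i\pi(z')\|_p^p=\|S(h_iz')\|_p^p\le\|S\|^p\varphi_i(z')$$
for every $i$. Therefore $c\le\|S\|^p$.

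Let $E$ be the weighted expectation determined by $E_0$ and $c$. Then $\varphi\circ E=\psi$ on $\pi(1)N\pi(1)$, and compression by $\pi(e_i)$ gives $\varphi_i\circ E=|k_i|^p$. By (2) and (8),
$$S(ah_i)=\lambda(a)w|k_i|=w\pi(a)\iota_E(h_i)=w\,\iota_E(ah_i).$$
The spaces $Mh_i$ span a dense subspace of $L^p(M)$, so $S=w\,\iota_E$. ∎

## 5. Proofs of Theorems A and B and Corollary C

**Proof of Theorem B.** Assume condition 1 and decompose $T$ by Proposition 1. Apply Proposition 2 to $T_1$, and to $T_2$ regarded as a map on $L^p(M^{\rm op})$. We get $T_j=w_j\iota_{E_j}$, with $E_j$ a weighted expectation along $\pi_j=\rho_j$. The partial isometries $w_1,w_2$ have orthogonal initial projections and orthogonal final projections. So condition 3 holds with $w=w_1+w_2$.

Assume condition 3. By (2), each $\iota_{E_j}$ preserves orthogonality. Their ranges lie in orthogonal corners, and $w^*w$ acts as the identity on both. This gives condition 2 and, by (P1) and (2), the norm formula. Condition 2 trivially implies condition 1. ∎

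**Proof of Theorem A.** *Every isometry has the form (1).* By (P4), an isometry $T$ preserves orthogonality, so Theorem B applies. Put $c_j=E_j(1)$. The norm formula forces $c_1+c_2=1$.

Set $J=\pi_1+\pi_2$ and $Q=E_1+E_2$. Then $Q$ is normal, unital and positive, and $Q(J(a))=c_1a+c_2a=a$. If $y\ge0$ and $Q(y)=0$, then $\pi_j(1)y\pi_j(1)=0$ for $j=1,2$, so $yJ(1)=0$. Thus $Q$ is faithful on $J(1)NJ(1)$. Finally, $\varphi\circ E_1\perp\varphi\circ E_2$, which gives (1).

*Every triple defines an isometry.* Let $(J,Q,w)$ be given. If $s(\varphi)\le e$, then $(\varphi\circ Q)(1-J(e))=\varphi(1-e)=0$, so
$$s(\varphi\circ Q)\le J(e).\tag{10}$$
Hence the preadjoint $Q_*:L^1(M)\to L^1(N)$ satisfies condition 1 of Theorem B. Apply that theorem with exponent 1 and take absolute values. We get $\varphi\circ Q=\varphi\circ(E_1+E_2)$ for all $\varphi\ge0$. Thus $Q=E_1+E_2$, and $E_1(1)+E_2(1)=1$.

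At exponent $p$, the map $\iota_{E_1}+\iota_{E_2}$ is therefore a linear isometry sending $\varphi^{1/p}$ to $(\varphi\circ Q)^{1/p}$. By (10), left multiplication by $w$ is isometric on its range.

*Uniqueness.* The identity $|T(\varphi^{1/p})|^p=\varphi\circ Q$ determines $Q$. If $Q$ is faithful on $J(1)NJ(1)$, then $J(1)=\bigvee_\varphi s(\varphi\circ Q)$, and so (1) determines $w$. The support map $\rho$ of §3 satisfies $\rho(e)\le J(e)$ by (10). Since $\rho(e)+\rho(1-e)=\rho(1)=J(1)$, we conclude that $J=\rho$. ∎

**Proof of Corollary C.** (a) Given an isometry, use the notation above and put $z=s(c_1)$. Then $1-z\le s(c_2)$, so
$$\pi_1(M)\oplus\pi_2(M(1-z))\cong Mz\oplus(M(1-z))^{\rm op}.$$
On the corner with unit $\pi_1(1)+\pi_2(1-z)$, compress to the two diagonal blocks and apply the conditional expectations underlying $E_1$ and $E_2$. This is a faithful normal conditional expectation onto the displayed algebra. The converse is (P2).

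(b) The case $p=2$ is clear. Otherwise, multiply on the left by $w^*$, compress to the diagonal blocks $\pi_j(1)L^p(N)\pi_j(1)$, and apply the left inverses from (P2). This gives a contraction
$$L^p(N)\to L^p(M)\oplus_pL^p(M)$$
that sends $Tx$ to $(c_1^{1/p}x,c_2^{1/p}x)$.

For $p>1$ with conjugate exponent $p'$, follow it by $(y_1,y_2)\mapsto c_1^{1/p'}y_1+c_2^{1/p'}y_2$. This map is contractive, being the adjoint of an isometry on $L^{p'}(M)$. For $p=1$ use $y_1+y_2$. The composite is a contractive left inverse $R$ of $T$, and $TR$ is the required projection.

(c) By Propositions 1 and 2, each $\rho_j(M)$ is semifinite. It is also isomorphic or anti-isomorphic to a summand of $M$, so it is zero. Hence $T=0$. ∎

## 6. Proof of Theorem D

Put $f(k)=P(k^{1/m})$ for $k\in L^{p/m}(M)_+$. This function is continuous and positively homogeneous. It suffices to prove
$$f(k_1+k_2)=f(k_1)+f(k_2).\tag{11}$$
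Indeed, $f$ then has a unique linear extension $\Phi$, which is continuous by the decomposition in (P1). The polynomial $P(x)-\Phi(x^m)$ vanishes on the positive cone, and hence on its span.

**Step 1: reductions.** If $X$ is locally convex, we can test (11) with continuous functionals. So assume that $X$ is quasi-Banach.

Orthogonal additivity lets us treat the finite and properly infinite summands of $M$ separately. On the finite summand, (11) follows from the semifinite theorem [1, Theorem 3.2] quoted in the introduction. Assume therefore that $M$ is properly infinite.

There are projections $e_n\uparrow1$ with $1-e_n\sim1$. By continuity, we may replace $k_i$ by $e_nk_ie_n$, and then replace $(k_1,k_2)$ by $(k_1+\delta k_2,k_2+\delta k_1)$ with $\delta>0$. Put
$$h=x_0=(k_1+k_2)^{1/m},\qquad x_1=k_1^{1/m},\qquad x_2=k_2^{1/m},\qquad e=s(h).$$
After these replacements:

* $\varepsilon h^m\le x_i^m\le h^m$ for some $\varepsilon>0$ and $i=0,1,2$;
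* there are partial isometries $v_0=e,v_1,\dots,v_m$ with initial projection $e$ and mutually orthogonal final projections.

**Step 2: similarities.** For invertible $g\in M$, the polynomial $x\mapsto P(gxg^{-1})$ is again additive on orthogonal positive elements.

To see this, write $g=u\exp(a)$ with $u$ unitary and $a=a^*$, and put $g_\zeta=u\exp(\zeta a)$. For orthogonal $x,y\ge0$, the entire function
$$P(g_\zeta(x+y)g_\zeta^{-1})-P(g_\zeta xg_\zeta^{-1})-P(g_\zeta yg_\zeta^{-1})$$
vanishes on $i\mathbb R$, where $g_\zeta$ is unitary. So it vanishes at $\zeta=1$.

**Step 3: analytic cocycles.** Let
$$\Omega=\{|\operatorname{Re}\zeta|<m/2\},\qquad\Sigma=\{-m/2<\operatorname{Re}\zeta<1-m/2\}.$$
If $\zeta\in\Sigma$, then $\zeta,\zeta+1,\dots,\zeta+m-1$ all lie in $\Omega$.

Fix $x\in\{x_0,x_1,x_2\}$. The Löwner–Heinz inequality gives $\varepsilon h^{2s}\le x^{2s}\le h^{2s}$ for $0<s\le m/2$. For vectors $\xi,\eta$ in the ranges of $1_K(x)$ and $1_K(h)$, it follows that
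$$|\langle x^{-\zeta}\xi,h^{\bar\zeta}\eta\rangle|\le\varepsilon^{-1/2}\|\xi\|\|\eta\|\qquad(\zeta\in\Omega).$$
These forms define a bounded holomorphic operator function $u$ on $\Omega$, supported on $e$, with
$$1_K(h)\,u(\zeta)\,1_K(x)=h_K^\zeta\,x_K^{-\zeta}.\tag{12}$$
On the imaginary axis, $u(it)=h^{it}x^{-it}$ is a Connes cocycle, and is a unitary of $eMe$. By analytic continuation, $u$ takes values in $eMe$. Interchanging $h$ and $x$ gives a bounded holomorphic inverse $u(\zeta)^{-1}$ in $eMe$.

By (12) and (P3),
$$u(\zeta+1)\,x=h\,u(\zeta)\qquad(\zeta,\zeta+1\in\Omega).\tag{13}$$
Define elements of $eL^p(M)e$ by
$$x[\zeta]=u(\zeta)\,x\,u(\zeta)^{-1}\quad(\zeta\in\Omega),\qquad y_x(\zeta)=u(\zeta)\,x\,u(\zeta+m-1)^{-1}\quad(\zeta\in\Sigma).$$

For $\zeta\in\Sigma$, both $-\zeta$ and $\zeta+m-1$ have positive real part, so the corresponding powers of $x$ are measurable. By (12), its counterpart for the inverse, and (P3),
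$$1_K(h)u(\zeta)=h_K^\zeta x^{-\zeta},\qquad u(\zeta+m-1)^{-1}1_K(h)=x^{\zeta+m-1}h_K^{1-m-\zeta}.$$
Thus $1_K(h)y_x(\zeta)1_K(h)=h_K^\zeta\,x^m\,h_K^{1-m-\zeta}$. Since $x_0^m=x_1^m+x_2^m$, (P3) yields
$$y_{x_0}(\zeta)=y_{x_1}(\zeta)+y_{x_2}(\zeta).\tag{14}$$

**Step 4: a cyclic identity.** Fix $x$ as above and $\zeta\in\Sigma$. With indices running from $0$ to $m-1$, put
$$g=\sum_jv_ju(\zeta+j)v_j^*+1-\sum_jv_jv_j^* .$$
This element is invertible. Define a polynomial on scalar $m\times m$ matrices by
$$R(c)=P\Big(g\sum_{i,j}c_{ij}v_ixv_j^*\;g^{-1}\Big).$$
By Step 2, for mutually orthogonal projections $r_l$ we have
$$R\Big(\sum_l\omega_lr_l\Big)=\sum_l\omega_l^mR(r_l).$$
This holds first for $\omega_l\geq0$, and then for all complex $\omega_l$, since both sides are polynomials.

Let $e_{ij}$ be the matrix units and let $|t_0|=\dots=|t_{m-1}|=1$. The matrix
$$c=t_0e_{0,m-1}+\sum_{j=1}^{m-1}t_je_{j,j-1}$$
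is unitary, and $c^m=t_0\cdots t_{m-1}1$. Its spectral decomposition therefore gives
$$R(c)=t_0\cdots t_{m-1}R(1)=t_0\cdots t_{m-1}\sum_jR(e_{jj}).$$
Let $A$ be the symmetric $m$-linear map associated with $P$. Comparing coefficients of $t_0\cdots t_{m-1}$ and using (13), we obtain
$$\sum_{j=0}^{m-1}P\big(v_j\,x[\zeta+j]\,v_j^*\big)=m!\,A\big(v_0y_x(\zeta)v_{m-1}^*,\ v_1hv_0^*,\dots,v_{m-1}hv_{m-2}^*\big).\tag{15}$$
The right side depends on $x$ only through $y_x(\zeta)$, and it is linear in that argument. The same identity holds for any ordered choice of $m$ distinct members of $v_0,\dots,v_m$.

**Step 5: Liouville's theorem.** For $0\le i\le m$ define
$$G_i(\zeta)=P(v_ix_0[\zeta]v_i^*)-P(v_ix_1[\zeta]v_i^*)-P(v_ix_2[\zeta]v_i^*).$$
These functions are bounded and analytic on $\Omega$, since they are bounded multilinear expressions in bounded holomorphic $M$-valued functions. By (14) and (15),
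$$\sum_{j=0}^{m-1}G_{i_j}(\zeta+j)=0\qquad(\zeta\in\Sigma)$$
for all distinct $i_0,\dots,i_{m-1}\in\{0,\dots,m\}$.

Replacing $i_0$ by the unused index shows that all the $G_i$ agree on $\Sigma$, and hence on $\Omega$. Their common value $G$ satisfies
$$G(\zeta)+G(\zeta+1)+\dots+G(\zeta+m-1)=0\qquad(\zeta\in\Sigma).\tag{16}$$

Solving (16) for its last term extends $G$, boundedly and analytically, one unit to the right of $\Omega$. Solving for the first term extends it one unit to the left. Repeating this gives an entire function that satisfies (16) everywhere and is bounded on every vertical strip of finite width.

Subtracting consecutive instances of (16) gives $G(\zeta+m)=G(\zeta)$. So $G$ is bounded on $\mathbb C$. By (P9) it is constant, and by (16) the constant is zero. Finally,
$$0=G_0(0)=f(k_1+k_2)-f(k_1)-f(k_2),$$
which is (11). ∎
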